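\documentclass[reqno]{amsart}
\usepackage[hmargin=2.5cm,top=2cm,bottom=2cm,includehead]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}
\newcommand{\sM}{\mathscr M}\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}\newcommand{\fl}{\mathfrak l}
\newcommand{\sd}{\mathsf d}\newcommand{\sa}{\mathsf a}
\newcommand{\tf}{\mathsf f}\newcommand{\ts}{\mathsf s}
\newcommand{\one}{\mathbf 1}\newcommand{\wh}{\widehat}
\newcommand{\pa}{\partial}\newcommand{\na}{\nabla}
\newcommand{\vf}{\varphi}
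\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Failure of enhanced dissipation above the stability threshold]
{Failure of Enhanced Dissipation Above the Stability Threshold for the
Vlasov-Poisson-Fokker-Planck System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Vlasov-Poisson-Fokker-Planck system near a Maxwellian, with
collision frequency $\nu\ll1$. Perturbations of size
$c\nu^{\frac{1-3s}{3-3s}}$ in the Gevrey class with Fourier exponent
$0<s<\frac13$ are known to homogenize at the rate $e^{-c\nu^{1/3}t}$. We prove
that this power of $\nu$ is optimal for every such $s$, and that enhanced
dissipation itself fails in $L^2$ above it. From data of size
$\nu^{\frac{1-3s}{3-3s}-o(1)}$, the electric field returns with size
$\nu^{\frac23+o(1)}$ at a prescribed time, which can be much later than
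$\nu^{-\frac13}\log\frac1\nu$. In every Sobolev space, data of size
$\nu^{\frac13}(\log\frac1\nu)^{2+o(1)}$ produce a field of the same size and norm
inflation in $H^7$, and data of size $\nu^{\beta-o(1)}$, $0<\beta<\frac13$,
produce a field of size $\nu^{2\beta+o(1)}$ at a time of order $\nu^{2\beta-1}$.
The mechanism is an echo cascade which leaves behind an unstable spatial average.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A weakly collisional plasma near equilibrium is expected to become spatially
homogeneous long before it thermalizes: transport creates fine velocity scales,
and collisions erase them. Plasma echoes work against this process. The threshold
problem asks how large a smooth perturbation can be before they defeat it.

We study this question on $\T^d\times\R^d$, $\T=\R/2\pi\Z$, for the system
\begin{equation}\label{VPF}
\pa_tF+v\cdot\na_xF+E\cdot\na_vF=\nu\big(\Delta_vF+\na_v\cdot(vF)\big),\qquad
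E=\na_x\Delta_x^{-1}\rho,\qquad \rho=\int F\,dv-1 .
\end{equation}
We write $F=\sM+f$, where $\sM=(2\pi)^{-d/2}e^{-|v|^2/2}$ and $\iint f=0$. Let
$P_0$ be the average in $x$ and $P_{\neq}=1-P_0$. In the linearized dynamics
$P_0f$ relaxes on the time scale $\nu^{-1}$, whereas $P_{\neq}f$ is bounded by a
multiple of $e^{-c\nu^{1/3}t}$. The latter property is called enhanced
dissipation.

\underline{Collisionless damping and plasma echoes.}
Nonlinear Landau damping was proved by Mouhot and Villani \cite{MV}. It holds for
Fourier weights $e^{\lambda\la k,\xi\ra^s}$ with $s\ge\frac13$ \cite{BMM,IPWW}. The
obstruction at lower regularity is a chain of echoes. Such chains were constructed
by Bedrossian \cite{Be} and studied further by Zillinger \cite{Zi} and Luo
\cite{Lu3}. Grenier, Nguyen and Rodnianski \cite{GNR} built solutions as
convergent series of echoes.

\underline{Weak collisions and stability thresholds.}
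Sobolev perturbations of size $c\nu^{1/3}$ are stable for nonlinear Fokker-Planck
collisions \cite{Bj} and for Landau collisions \cite{CLT}. For \eqref{VPF} and
$0<s<\frac13$, $\lambda_0>0$, $m_0\ge\frac d2+2$, Luo \cite[Theorem 1.1]{LY} proved
that
\begin{equation}\label{stab}
\|\la v\ra^{m_0}e^{\lambda_0\la\na\ra^s}f(0)\|_{L^2}=\varepsilon\le
c\nu^{\frac{1-3s}{3-3s}}
\quad\Longrightarrow\quad
\|P_{\neq}f(t)\|_{L^2}\le C\varepsilon e^{-c\nu^{1/3}t},
\end{equation}
and left open whether the exponent is optimal. Bedrossian, Zhao and Zi \cite{BZZ}
obtained the same relation between size and regularity for nonlinear
Fokker-Planck collisions.

The closest earlier work is \cite{Lu}. There Luo constructs solutions of
\eqref{VPF} with data of size $\nu^{1/3}(\log\frac1\nu)^{7/3}$ in $H^N$,
$N\ge10^4$, whose transport profile exceeds $\nu^{-1}$ in $H^{304}$ at a time of
order $\nu^{-1/3}$. The Gevrey version has data of size $\nu^{\frac{1-3s}{3-2s}}$
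and inflation in a norm of infinite order. These solutions still satisfy an
enhanced dissipation estimate in $H^{296}$. For Landau collisions, Zhao and Zi
\cite{ZZ} prove inflation in $H^{N-4}$ from $H^N$ data of size
$\nu^{1/3}(\log\frac1\nu)^{p}$, $p>N+\frac72$. In both papers the instability is
measured by high derivatives. For \eqref{VPF} without velocity regularity, Zhao
and Zi \cite{ZZlow} identify the threshold $\nu^{1/2}$. Their instability comes from
a narrow Penrose-unstable ripple in the datum, and such a ripple is large in high
Sobolev norms.

\underline{The present work.}
We show that the nonlinear dynamics can create an unstable ripple out of small
smooth data. This lowers both sizes in \cite{Lu} and closes the gap in the
exponent with \eqref{stab}. It also gives an instability which is visible in
$L^2$ and in the electric field.

\subsection{Main results}
Fix $d\ge1$, $0\le s<\frac13$, $N\ge0$, $\lambda_0\ge0$ and an integer $m_0\ge2$.
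Set
\[
\|f\|_{\cX}=\big\|\la v\ra^{m_0}\la\na\ra^Ne^{\lambda_0\la\na\ra^s}f\big\|_{L^2_{x,v}} .
\]
The case $s=0$ is a weighted Sobolev space. By a solution we mean a global
classical solution of \eqref{VPF} with $F>0$ and $\iint f=0$.

\begin{thm}\label{T1}
There are $\delta,C,\nu_0>0$ such that the following holds for $0<\nu<\nu_0$.
\begin{enumerate}
\item If $s=0$, then for every
$\check T\in[\frac12\nu^{-1/3},\,\nu^{-1/3}(\log\log\frac1\nu)^{1+\delta}]$ there is
a solution satisfying \eqref{concl} and
\[
\|f(0)\|_{\cX}\le\nu^{\frac13}\big(\log\tfrac1\nu\big)^2\big(\log\log\tfrac1\nu\big)^C .
\]
\item If $0<s<\frac13$, then for every
$\check T\in[\frac12\nu^{-1/3},\,\nu^{-1/3}(\log\frac1\nu)^{1+\delta}]$ there is a
solution satisfying \eqref{concl} and
\[
\|f(0)\|_{\cX}\le\nu^{\frac{1-3s}{3-3s}}\exp\big((\log\tfrac1\nu)^{1-\delta}\big).
\]
\end{enumerate}
The conclusion in both cases is
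\begin{equation}\label{concl}
\|E(\check T)\|_{L^2}\ge\frac{\nu^{2/3}}{\log\frac1\nu},\qquad
\|P_{\neq}f(\check T)\|_{L^2}\ge\nu^{1.1},\qquad
\|\la\na_x,\na_v\pm\check T\na_x\ra^{7}f(\check T)\|_{L^2}>\frac1\nu .
\end{equation}
\end{thm}

Larger data can postpone homogenization almost until the thermal time.

\begin{thm}\label{T2}
For each $\beta_0>0$ there are $c,C,\nu_0>0$ with the following property. Let
$0<\nu<\nu_0$,
\[
\nu^{-\beta_0}\le B\le\frac{\nu^{-1/3}}{\log\frac1\nu},\qquad
\frac12\nu^{-1/3}\le\check T\le\frac1{20\nu B^2}.
\]
Then there is a solution with
\[
\|f(0)\|_{\cX}\le B^{3s-1}\big(\log\tfrac1\nu\big)^Ce^{C(\log\frac1\nu)^{3s}},\qquad
\|E(\check T)\|_{L^2}\ge cB^{-2}\big(\log\tfrac1\nu\big)^{-6},
\]
which also satisfies the last two inequalities in \eqref{concl}.
\end{thm}

\begin{cor}\label{C}
Let $0\le s<\frac13$, $\beta<\frac{1-3s}{3-3s}$ and $c,C>0$. For all small $\nu$
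there is a solution with $\|f(0)\|_{\cX}\le\nu^\beta$ for which the estimate
\[
\|P_{\neq}f(t)\|_{L^2}\le\nu^{-C}e^{-c\nu^{1/3}t},\qquad t\ge0,
\]
is false. In particular, the exponent in \eqref{stab} is optimal for every
$0<s<\frac13$.
\end{cor}

\begin{rmk}
Our data exceed the size in \eqref{stab} by a factor $\nu^{-o(1)}$, and we do not
know whether a large constant would suffice. We do not claim that the times in
the theorems are the longest possible. Unlike \cite{Lu}, we give no decay
estimate after the time $\check T$.
\end{rmk}

\subsection{Notations and conventions}
Multiplying a one-dimensional solution by the Maxwellian in $v_2,\dots,v_d$ gives
a solution in dimension $d$ with the same bounds, up to constants. We therefore
take $d=1$ and set $\wh f(k,\xi)=\frac1{2\pi}\iint fe^{-ikx-i\xi v}dx\,dv$. All
Fourier transforms below are real and invariant under $(k,\xi)\mapsto(-k,-\xi)$,
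so we usually define them only for $k>0$. We fix nonnegative functions
\[
\vf\in C_c^\infty((0,1)),\quad\int\vf=1,\qquad
\chi\in C_c^\infty((1.01,1.04)),\quad\chi_1(x)=x\chi(x),\quad\int\chi_1=2 .
\]
All wave numbers are multiples of a large integer $k_0$, which is fixed before
$\nu$ is taken small. The symbol $o(1)$ refers to $\nu\to0$, and $\sim$ denotes
comparability. Constants do not depend on $\nu$, $B$ or $\check T$. The constants
in $O(k^{-2})$ and $O(k_0^{-2})$ do not depend on $k_0$ either.

\subsection{Main idea of the proof}
The proof combines three mechanisms.

(a) A ripple in $P_0F$ with velocity frequency $B\ll\nu^{-1/3}$ survives until
time $1/(\nu B^2)$. We make it just steep enough to be unstable, in the sense of
Penrose \cite{Pe}, at the wave number $k_0$. The coupling at wave number $k$ is
proportional to $k^{-2}$, so the ripple is harmless for $|k|\ge n\gg k_0$. It can
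thus be built perturbatively by a $2\pi/n$-periodic solution. We then break this
symmetry slightly, and the size of the defect determines when the instability
appears.

(b) The ripple is the last link of a \emph{short chain} of echoes
$nJ\to n(J-1)\to\dots\to n\to0$ at frequency $B$. Seeding this chain in the
datum gives Theorem~\ref{T2}. For $s>0$ it cannot reach the size in
\eqref{stab}.

(c) For Theorem~\ref{T1} we first amplify two waves, with frequencies near
$A\gg\nu^{-1/3}$, along a \emph{long chain} driven by a background with wave
number $p$. Collisions destroy this background near time $(\nu p^2)^{-1/3}$. This
is early enough for the beat of the two waves to seed the short chain. In the
Gevrey case we need $p$ slightly larger than $(\log\frac1\nu)^3$, and the cost
$e^{\lambda_0p^s}$ is $\nu^{-o(1)}$ because $s<\frac13$. A family of much weaker
background modes carries the two waves through the initial collisional damping,
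which is what limits the construction in \cite{Lu}.

The field-free background and the polynomial tail used for positivity follow
\cite{Zi,Lu}. Correcting a growing approximate solution by a remainder of higher
order is the method of \cite{GS,Gr}, used for echoes in \cite{DM,Lu}.

\subsubsection{Coordinate shift and expansion in echoes}
From now on the physical time is $\tilde t$. Using the shift of \cite{Bj}, put
\[
t=\frac{1-e^{-\nu\tilde t}}\nu,\qquad\omega=\frac1{1-\nu t},\qquad
g(t,k,\xi)=\wh F(\tilde t,k,\omega(\xi-kt)).
\]
Let $T$ be the value of $t$ at $\tilde t=\check T$. We record the density as
$R(k,\xi)=g(\xi/k,k,\xi)$, $k\neq0$, and call $\xi/k$ the \emph{time} of
$(k,\xi)$. Then \eqref{VPF} becomes
\begin{equation}\label{geq}
\pa_tg+\nu\omega^3(\xi-kt)^2g=-\omega^2(\xi-kt)\sum_{\ell\ne0}
\frac{R(\ell,\ell t)}\ell\,g(t,k-\ell,\xi-\ell t).
\end{equation}
A \emph{line} ending at $(k,\xi)$ consists of a starting point $(m,\zeta)$ and
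$j\ge0$ \emph{kicks} $(\ell_i,\xi_i)$ such that
$(k,\xi)=(m,\zeta)+\sum(\ell_i,\xi_i)$ and the times $\tau_i=\xi_i/\ell_i$ satisfy
$0<\tau_1<\dots<\tau_j<t=\xi/k$. Iterating Duhamel's formula gives
\begin{equation}\label{series}
R(k,\xi)=\sum_{j\ge0}\ \sum_{\ell_1,\dots,\ell_j}\int\wh F(0,m,\zeta)\,e^{-D}
\prod_{i=1}^j\frac{-\omega(\tau_i)^2\eta(\tau_i)R(\ell_i,\xi_i)}{\ell_i|\ell_i|}\,d\xi_i,
\end{equation}
where $\eta(u)=\zeta-mu-\sum\ell_i(u-\tau_i)_+$ and
$D=\nu\int_0^t\omega^3\eta^2du$. Since $\eta(t)=0$, we have
$\eta(u)=\zeta(1-\frac ut)+\sum\ell_i\min(u,\tau_i)(1-\frac{\max(u,\tau_i)}t)$. Thus
\begin{equation}\label{eta}
|\eta(u)|\le|\zeta|+\sum|\xi_i|\Big(1-\frac{\tau_i}t\Big),\qquad
\sum\ell_i\Big(1-\frac{\tau_i}t\Big)=\frac\zeta t-m .
\end{equation}

It suffices to solve \eqref{series} with $\sum_k\sup_\xi|R|<\infty$. Indeed, by
Cauchy-Schwarz and
\begin{equation}\label{CS}
\int_0^t\eta(\tau)^2e^{-2\nu\int_\tau^t\eta^2}d\tau\le\frac1{2\nu},
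\end{equation}
the Duhamel operator of \eqref{geq} has small norm in $\sum_k\sup_{t,\xi}|g|$ on
short time intervals. So the series converges to the solution of the linear
equation with the given field. The same estimate gives uniqueness in this class
for the nonlinear equation. In one dimension $E$ is bounded in terms of the mass,
and our smooth positive data generate global classical solutions by the standard
theory \cite{De,VO}.

\subsubsection{Choice of parameters}
Write $B=\nu^{-1/3}/L$ and $r=B^{-1/2}$. We use parameters $n\in k_0\N$, $J$ and
$t_1$ related by $t_1=B/(nJ)$, and we set
\[
\Gamma=100\log\frac T{t_1},\qquad b_n=\frac{100n^2J^3}B,\qquad
G(t)=\frac{nb_nt^3}{B^2}=100\Big(\frac t{t_1}\Big)^3 .
\]
Amplitudes $b_m$ which are not specified are zero.

\emph{Regime I (Theorem~\ref{T2}).} Let $n$ be the least multiple of $k_0$ above
$(100\log\frac1\nu)^3$. Put $J=\lceil n^2B^s\rceil$, $t_0=B/(nJ+k_0)$, $t_2=0$ and
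$K=1$.

\emph{Regime II (Theorem~\ref{T1}).} Fix $\max(s,\frac14)<\sigma<\frac13$, and
then $0<\delta<\min(\frac1{100},1-\frac s\sigma)$ with $(3+12\delta)\sigma<1$. Put
\begin{gather*}
K=(N+10)\nu^{-\frac s{3-3s}}\log\tfrac1\nu,\quad\fl=\log K,\quad
L=\fl^{\frac12+\delta},\quad n\sim\fl^{\frac12+2\delta},\quad
p\sim\fl^{3+12\delta},\quad p\in n\N,\\
\alpha=\fl^{-4},\quad A=K\Big(\frac{3\alpha p}\nu\Big)^{1/3},\quad
b_p=\frac{p^2K^3}A,\quad b_{pm}=b_pK^{-10}e^{-(pm)^\sigma}\ \ (m\ge2),\\
t_*=\frac A{pK},\qquad
G_p(t)=\frac{pb_pt^3}{A^2}e^{-\nu p^2t^3/3}=(t/t_*)^3e^{-\alpha(t/t_*)^3}.
\end{gather*}
Let $t_1$ be the larger root of $G_p=1$. This determines $J$. Finally put
$\ell_0=\alpha\fl pK^2$, $t_0=A/(4\ell_0)$, $t_2=\fl^\delta t_1$ and
$\vartheta=B/A$. Since $\nu p^2t_1^3\sim\log\fl$, we have
\begin{equation}\label{II}
\begin{gathered}
J=\fl^{1+5\delta+o(1)},\quad K\vartheta\sim\fl^{-\frac16-5\delta},\quad
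\frac A{pt_1}=K\fl^{-\frac43+o(1)},\quad\frac B{nt_0}=o(K),\quad
\frac AT\ge K\fl^{-C},\\
pb_pT\le K^2\fl^C,\qquad nb_nT\le\fl^C,\qquad
\log_+G_p+|t\pa_t\log G_p|\le C\log\fl\quad(t\le2t_1).
\end{gathered}
\end{equation}

In both regimes $L,\Gamma\to\infty$, $\omega=1+O(B^{-2})$ on $[0,T]$, and
\begin{equation}\label{both}
\frac{LB}4\le T\le\frac1{20\nu B^2},\qquad n\ge\Gamma^3,\qquad J\ge n^2,\qquad
J+K\le\nu^c\sqrt B,\qquad nt_0\ge\sqrt B .
\end{equation}
We call a quantity \emph{negligible} if it is $O(e^{-c\sqrt B})$. It remains so
after multiplication by $\nu^{-C}e^{C(J+K)}$.

\subsubsection{The background and the perturbation}
Let $\mathscr P$ be the probability density proportional to $(9+v^2)^{-m_0}$, and
let $\epsilon=C_0\sum_mb_m$. Define $\bar F$ by
\begin{equation}\label{bg}
P_0\bar F=(1-\epsilon)\sM+\epsilon\mathscr P,\qquad
\wh{\bar F}(-m,\zeta)=\wh{\bar F}(m,-\zeta)=-b_m\vf(\zeta)\quad(m>0).
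\end{equation}
We take $C_0$ so large that $\bar F\ge\frac\epsilon2\mathscr P$. We have
$|\wh{\bar F}(0,\zeta)|\le Ce^{-2|\zeta|}$, and $\bar F$ does not contribute to the
term $j=0$ of \eqref{series}. For $F(0)=\bar F+h$, that equation reads
\begin{equation}\label{fix}
R=\cH_0h+\cK R+\cN(h,R),\qquad
\cN(h,R)=\sum_{j\ge2}\cN_j(R,\dots,R)+\sum_{j\ge1}\cH_j(h;R,\dots,R).
\end{equation}
Here $\cH_j$ collects the lines with $j$ kicks which start from $h$, while $\cK$
(for $j=1$) and $\cN_j$ collect those which start from $\bar F$. The multilinear
maps are symmetrized in the densities. The theorems follow from the next
statement.

\begin{prop}\label{P}
Let $k_0$ be large and $\nu$ small. In each regime there is a real function $h$
with $P_0h=0$ such that:
\begin{enumerate}
\item In regime I, $\wh h$ is supported in $|k|+|\xi|\le2B$ and
$|\pa_\xi^j\wh h|\le C_j50^{-J}$. In regime II, it is supported in
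$|k|+|\xi|\le2K\nu^{-1/3}$ and $|\pa_\xi^j\wh h|\le C_je^{-2.9K}$.
\item Equation \eqref{fix} has a solution up to time $T$ with
$\sum_k\sup_\xi|R|<\infty$ and $R(k_0,k_0T)\ge c(nB)^{-2}$.
\end{enumerate}
\end{prop}

\subsection{Organization of the paper}
Section~\ref{s2} contains weighted estimates for the terms of \eqref{fix}.
Section~\ref{s3} analyzes the two linear chains. Section~\ref{s4} computes the beat
and constructs an approximate solution. Section~\ref{s5} corrects it and proves
Proposition~\ref{P}. Section~\ref{s6} deduces the main results, and the appendix
contains a lemma on renewal inequalities.

\section{Weighted estimates}\label{s2}
All densities below vanish at times less than $t_0$. Put $G_*=\max(10,G/2)$ and
\[
\lambda=\lambda_1+\lambda_2,\quad
\lambda_1(t)=\int_t^T\frac{\log G_*(u)}{nu^2}du,\quad
\lambda_2(t)=\frac{\log(T/t)}{\Gamma B},\quad
\psi(t)=\int_t^T\frac A{pu^2}\log_+\frac{1+G_p(u)}2du .
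\]
These functions are extended by zero beyond $T$. Let $\sd(\xi)=\dist(\xi,A\Z)$. In
regime I we take instead $\psi=0$ and $\sd(\xi)=|\xi|$. We have
$B\lambda(t)\le CB/(nt)$ for $t\le t_1$, $\psi=0$ for $t\ge t_1$, and
\begin{equation}\label{psi}
\psi\le K\int_0^1\log\frac{1+x^{-3}}2dx\le\Big(3-\log2+\frac14\Big)K\le2.56K .
\end{equation}
For $a=1,2,3$ define $\Omega_a(t,\xi)=\lambda(t)\sd_a(\xi)+\psi(t)q_a(\xi)$, where
\begin{gather*}
\sd_1=\max(\sd,\tfrac B2),\qquad\sd_2=\max(\sd,B),\qquad
\sd_3=\max\big(\sd_2,\min(3|\xi|,\tfrac32B,3B-|\xi|)\big),\\
q_1=\max\big(1,\tfrac{|\xi|}{A+B}\big),\qquad q_2=q_3=\max\big(2,\tfrac{|\xi|}{A+B}\big).
\end{gather*}
Each $\Omega_a$ is nonincreasing in $t$ and $r$-Lipschitz in $\xi$ for $t\ge t_0$.
Moreover $0\le\Omega_3-\Omega_2\le B\lambda/2$, and $\Omega_3=\Omega_2$ outside
$\frac B3\le|\xi|\le\frac{3B}2$. Since $\sd$ is subadditive,
\begin{equation}\label{sub}
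\Omega_a\Big(t,\zeta+\sum\xi_i\Big)\le r|\zeta|+\sum\Omega_{a_i}(t,\xi_i)
\qquad\text{if }a_i\in\{1,2\}\text{ and }a\le\sum a_i .
\end{equation}
We also use the polynomial weight
\[
\mu=\Big(1+\frac{\mathfrak m}{100}\Big)^{-4},\qquad
\mathfrak m(\xi)=\min_{q,q'\in\Z}\Big(|q|+|q'|+\frac{|\xi-qA-q'k_0T|}B\Big),
\]
with $q=0$ in regime I. The function $\mathfrak m$ is subadditive and
$B^{-1}$-Lipschitz, and $\int\mu\le CB$. Hence
\begin{equation}\label{mu}
\mu*\mu\le CB\mu,\qquad\mu^2*\mu^2\le CB\mu^2,\qquad|(\log\mu)'|\le0.04/B .
\end{equation}
Let $\Theta(t)=K^{20}$ for $t\le t_2$ and $\Theta(t)=1$ otherwise. Our norms are
\[
\|R\|_a=B^2\sum_{k\ne0}\ \sup_{t_0\le\xi/k\le T}
\frac{\Theta(\xi/k)e^{\Omega_a(\xi/k,\xi)}}{\mu(\xi)}|R(k,\xi)|,\qquad
\|R\|_a^*=\|R\|_a+K\|\one_{t\le t_2}R\|_a .
\]
For a datum $h$ we define $|h|_a$ in the same way from $\wh h$, with the weights
evaluated at time $t_0$ and the supremum taken over all $\xi$.

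We first describe $\cK$. Consider a line with one kick $(\ell,\xi')$, at time
$\tau$, which ends at $(k,\xi)$ with $k>0$. Then $\zeta-m\tau=k(t-\tau)>0$, so
\eqref{bg} forces $\zeta=\xi-\xi'>0$ and $\ell\ge k$. Thus $\cK$ does not raise the
wave number and does not lower the frequency. Its \emph{diagonal part} $\ell=k$
has kernel $O(k^{-2})\zeta e^{-2\zeta}$. A \emph{step} of length $m=\ell-k>0$ has
the nonnegative kernel
\begin{equation}\label{step}
b_m\vf(\zeta)\,\omega(\tau)^2(\zeta+m\tau)\ell^{-2}e^{-D},\qquad D\ge\nu m^2\tau^3/3 .
\end{equation}

\begin{prop}[Linear estimate]\label{lin}
The operator $\cG=(1-\cK)^{-1}$ satisfies $\|\cG S\|_3\le C\|S\|_3^*$.
\end{prop}
\begin{proof}
We fix $\ell>0$ and sum the weighted norms of the transitions from $\ell$. The
diagonal part contributes $O(\ell^{-2})$. Up to a factor $1+O(r)$, a step of
length $m$ contributes the supremum over $\xi'$ of
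$mb_m\tau\ell^{-2}e^{-D}e^{-Z}$, where
\begin{equation}\label{drop}
Z=\Omega_3(\xi'/\ell,\xi')-\Omega_3(\xi'/k,\xi')\ge
\frac mn\frac{\sd_3(\xi')}{\xi'}\log G_*(\tau)
+q_3(\xi')\big(\psi(\xi'/\ell)-\psi(\xi'/k)\big).
\end{equation}

\underline{Low frequencies.} Suppose that $\sd(\xi')=\xi'$, and put $x=\xi'/B$ and
$y=\sd_3(\xi')/\xi'\ge1$. The step of length $n$ contributes at most
\begin{equation}\label{short}
G(\tau)x^{-2}G_*(\tau)^{-y}\le2x^{-2}10^{1-y}\le\tfrac89 .
\end{equation}
Here we used that $y=\max(1,\frac3{2x})$ for $x\ge\frac12$, that
$y=\max(3,\frac1x)$ for $x\le\frac12$, and that $y^210^{1-y}$ decreases on
$[1,\infty)$. In regime II the longer steps contribute $o(1)$ in total, because
$p/n\gg\fl$. The sum is at most $0.9$ if $k_0$ is large. This treats regime I, and
the modes $\ell<A/(2T)$ in regime II.

\underline{High wave numbers.} Let $\ell\ge A/(2T)$. By \eqref{II}, all
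transitions other than the step of length $p$ contribute at most $\fl^CK^{-2}$.
For that step we may assume $x:=\xi'/A\ge\frac12$. It contributes at most
$G_p(\tau)x^{-2}e^{-Z+Cr}$, which is $o(1)$ if $\tau>t_2$. If $\tau\le t_1$, then
$\log G_p$ varies during the step by at most
$C(\log\fl)pt_1/\xi'=o(1)\,pB/(n\xi')$. So in all cases \eqref{drop} gives
\[
Z\ge\frac{2p}n\frac{\sd_2(\xi')}{\xi'}
+\max\Big(\frac2x,1-\vartheta\Big)\log_+\frac{1+G_p(\tau)}2 .
\]
For $x\ge\frac32$ the contribution is at most $\frac89+o(1)$. For
$\frac12\le x\le\frac32$ the last term is at least $x^{-1}\log_+G_p$, and
$\sd(\xi')=A|x-1|$. The logarithm of the contribution is then at most
\[
C(\log\fl)|x-1|+Cr-\frac{4p}{3n}\max(|x-1|,\vartheta)\le-\frac{p\vartheta}n\le-\frac3K .
\]

Thus in regime II the norm of $\cK$ is at most $1-1/K$, and it is at most $0.9$
on densities supported in $t>t_2$. We conclude by solving first on $t\le t_2$ and
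then on $t>t_2$.
\end{proof}

Put $\theta(\kappa)=\Gamma\kappa^{-2}$ in regime I and
$\theta(\kappa)=(L/\kappa)^{3/2}$ in regime II. Then $\theta(n)=o(1)$ and
$\theta(1)\le n^{3/2}$.

\begin{prop}[Multilinear estimates]\label{multi}
Let $R_i$ be supported in $|k|\ge\kappa_i$, where
$n\ge\kappa_1\ge\dots\ge\kappa_j\ge1$, and let $a_i\in\{1,2\}$. In regime I assume
that $\wh h$ is supported in $|\xi|\le2B$. Then
\begin{align}
\|\cN_j(R_1,\dots,R_j)\|_a^*&\le C^j\Big(\prod_{i\ge2}\frac\Gamma{\kappa_i^2}
+n^{-10}\prod_{i\ge1}\theta(\kappa_i)\Big)\prod_i\|R_i\|_{a_i},
&&j\ge2,\ a\le\sum_{i\ge1}a_i,\label{Nj}\\
\|\cH_j(h;R_1,\dots,R_j)\|_a^*&\le C^j|h|_{a_0}\prod_i\theta(\kappa_i)\|R_i\|_{a_i},
&&j\ge1,\ a\le\sum_{i\ge0}a_i.\label{Hj}
\end{align}
\end{prop}
\begin{proof}
We distribute the exponential weight by \eqref{sub} and number the kicks in time
order. Every term has at least two inputs. Hence the quotient of
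$(1+K\one_{t\le t_2})\Theta(t)$ by the factors $\Theta$ of the inputs is at most
$1$, and it is at most $2K^{-19}$ if $\tau_1\le t_2$. Put $\ell_*=\max|\ell_i|$.

\underline{Step 1: Lines with $\sd(\xi_i)=|\xi_i|$ for all $i$.} The decrease of
the weights provides a factor $e^{-Z_1-Z_2}$, where
\[
Z_1=\sum_i\max(|\xi_i|,\tfrac B2)\big(\lambda_1(\tau_i)-\lambda_1(t)\big)
\]
and $Z_2$ is defined in the same way from $\lambda_2$. By \eqref{eta},
$|\eta|\le|\zeta|+\Gamma BZ_2$. Therefore
\begin{equation}\label{prod}
\prod_{i\ge2}|\eta(\tau_i)|\le(j-1)!\,(\Gamma B)^{j-1}e^{Z_2+|\zeta|/B}.
\end{equation}
If $m=0$, then $|\eta(\tau_1)|=|\zeta|$. If $m\ne0$, then $m$ and $\zeta$ have
opposite signs and $|\eta(\tau_1)|\le2|m|\tau_1$. Put
$y=B(1-\tau_1/t)/(n\tau_1)$. By \eqref{eta} we have
$\sum|\ell_i|(1-\tau_i/t)\ge|m|\ge n$, and so
\[
Z_1\ge\frac{|m|}n\log G_*(\tau_1)+\frac y2\one_{|\xi_1|\le B/4},\qquad
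\frac B{\tau_1\ell_*}\le jy .
\]
If $|\xi_1|>B/4$, we also have $B/(\tau_1\ell_*)\le4$. Since
$nb_n\tau_1/G_*(\tau_1)\le2B^2/\tau_1^2$, in either case
\[
b_{|m|}|\eta(\tau_1)|e^{-Z_1}\le Cj^2\ell_*^2\beta_m,\qquad
\beta_m=\frac{|m|b_{|m|}}{nb_n}10^{1-|m|/n}.
\]
Set $\beta_0=1$, so that $\sum\beta_m\le C$. The weighted kernel is bounded by
\[
C^jj!\,\beta_me^{-|\zeta|}(\Gamma B)^{j-1}\ell_*^2\prod\ell_i^{-2}.
\]
This bound is symmetric in the kicks, so time ordering cancels the factor $j!$.
Now \eqref{mu} gives the first term of \eqref{Nj}. In regime I, a line from $h$
has $|\eta|\le2B+\Gamma BZ_2$. Applying the argument of \eqref{prod} to all $j$
kicks gives \eqref{Hj}.

\underline{Step 2: The other lines in regime II.} Fix the order of the arguments
and the wave numbers. Let $\rho_i$ be the contribution of the mode $\ell_i$ to the
norm of the corresponding argument. We may replace that argument by
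$\rho_iB^{-2}\mu$ and omit the exponential weights. Suppose that before the
$i$th kick the profile is bounded by $M\mu(\xi)$ at all times. Then \eqref{CS}
and \eqref{mu} bound it after this kick by
\begin{equation}\label{kick1}
C\nu^{-1/2}\rho_iB^{-2}|\ell_i|^{-3/2}M(\mu^2*\mu^2)^{1/2}
\le C(L/|\ell_i|)^{3/2}\rho_iM\mu .
\end{equation}
This proves \eqref{Hj}. If we know that $|\eta(\tau_i)|\le Y$, we can use instead
the bound
\begin{equation}\label{kick2}
CYB^{-1}\ell_i^{-2}\rho_iM\mu .
\end{equation}

For a line from $\bar F$, integration over the first kick gives
$M\le C\rho_1B^{-2}\ell_1^{-2}\gamma_m$. Here $\gamma_0=1$ and
$\gamma_m=\sup_{\tau_1}|m|b_{|m|}\tau_1e^{-\nu m^2\tau_1^3/3}$. We have
$\sum\gamma_m\le K^3$. If $\tau_1\le t_2$, the gain $K^{-19}$ and \eqref{kick1}
therefore give the second term of \eqref{Nj}.

For $\tau_1>t_2$ we have $\sum(1+|m|)\gamma_m\le K^2e^{-\fl^\delta}$. Some kick has
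$|\xi_i|\ge A/2$, so $\ell_*\ge K\fl^{-C}$. Let $i$ be the first index with
$|\ell_i|=\ell_*$. If $i=1$, the factor $\ell_1^{-2}$ cancels $K^2$. Otherwise we
apply \eqref{kick2} to the $i$th kick, with
\[
Y=|\zeta|+T(|m|+j\ell'),\qquad\ell'=\max_{i'<i}|\ell_{i'}| .
\]
The factor $\ell'$ is cancelled by the power $\ell'^{-3/2}$ or $\ell'^{-2}$ of the
kick which attains it. We apply \eqref{kick1} to the other kicks. In either case
at most three kicks lose their factor $\theta(\kappa)\ge n^{-3/2}$, and we gain
$\fl^Ce^{-\fl^\delta}\le n^{-15}$. This completes the proof of \eqref{Nj}.
\end{proof}

\begin{rmk}\label{causal}
In both proofs absolute values are taken inside the integrals, and kicks precede
the end of a line. The estimates therefore hold for any subfamily of lines and
on any interval $[t_0,t]$. They also hold when a positive nonincreasing function
of time is inserted in the norms of the output and of one density. Lines from
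$\bar F$ with $|\zeta|\ge B/1000$ gain a factor $e^{-cB}$.
\end{rmk}

\section{Linear analysis}\label{s3}
In \eqref{step} we have $0<\zeta<1$ and $m\tau\ge nt_0\ge1/r$. The function $\eta$ is
piecewise linear, with values $\zeta$, $\zeta+m\tau$, $0$ at the times $0,\tau,t$.
So the kernel of a step equals
\begin{equation}\label{freeze}
\vf(\xi-\xi')\,\sa(k,\ell;\xi)\,e^{O(r)(1+D_0)},\qquad
\sa(k,\ell;\xi)=\frac{mb_m\xi}{\ell^3}e^{-D_0},\qquad
D_0=\frac{\nu\xi^3m^2}{3\ell^2k}.
\end{equation}
We call $\bar\tf>0$ an \emph{envelope} of a function $\tf(\xi)$ if $|\tf|\le\bar\tf$
and $|\tf'|+|\bar\tf'|\le Cr\bar\tf$. Convolution with $\vf$ then changes $\tf$ and
$\bar\tf$ by $O(r)\bar\tf$. The diagonal part of $\cK$ maps any function bounded by
$\bar\tf$ to $O(k^{-2})\bar\tf$.

\subsection{The short chain}
Let $\iota\in\{0,k_0\}$. All congruences below are modulo $n$. For
$0<k=\iota+jn\le1.2nJ$ and $x=\xi/B\in[1,1.05]$, the gain which remains in the
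chain is
\[
V(k,\xi)=\prod_{i=1}^j\frac{nb_n\xi}{(\iota+in)^3}
=\prod_{i=1}^j\frac{100J^3x}{(i+\iota/n)^3}.
\]
Every factor is at least $50$. On the other hand, $\xi\lambda_2(\xi/k)\le1$ and
\[
\xi\lambda_1(\xi/k)\le\int_0^{k/n}\log\frac{50J^3x^3}{y^3}dy
\le o(1)+\log V(k,\xi)+\sum_{i=1}^j\Big(\log\frac{x^2}2+\frac Ci\Big).
\]
As $x^2/2<0.56$, we obtain
\begin{equation}\label{room}
e^{\xi\lambda(\xi/k)}\le C\,0.6^j\,V(k,\xi).
\end{equation}
Put $I=[1.005B,1.045B]$.

\begin{prop}[Response of the short chain]\label{shortchain}
Let $S$ be supported in $\{k\equiv\iota,\ 0<k\le1.2nJ,\ B\le\xi\le1.05B\}$, with
$\|S\|_2\le C\,0.81^J$. Suppose that $VS(k,\cdot)=\ts_k+o(1)\bar\ts_k$, where $\ts_k$
is supported in $I$ and has envelope $\bar\ts_k$. Suppose also that
\[
B^2\sum_k\ts_k=\chi(\xi/B)+o(1),\qquad B^2\sum_k\bar\ts_k\le Ce^{-cr\dist(\xi,I)},
\]
with the last constant $C$ independent of $k_0$. Let $Q_\iota$ solve
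$Q_\iota=S+\cK Q_\iota$ for $\xi\le1.05B$ and vanish for larger $\xi$. Then
$\|Q_\iota\|_2\le C$, the quantity $\|S+\cK Q_\iota-Q_\iota\|_3^*$ is negligible, and
on $[B,1.05B]$ we have, for $\iota=0$ and $\iota=k_0$ respectively,
\begin{equation}\label{Qend}
\frac{b_n\xi}{n^2}B^2Q_0(n,\xi)=\chi(\xi/B)+O(k_0^{-2}),\qquad
B^2Q_{k_0}(k_0,\xi)=\chi(\xi/B)+O(k_0^{-2}).
\end{equation}
\end{prop}
\begin{proof}
Only steps of length $n$ occur, since $2nJ<p$ in regime II. Put
$u_k=VQ_\iota(k,\cdot)$. As $|\pa_\xi\log V|\le CJ/B\le r$, formula \eqref{freeze}
gives
\[
u_k=VS(k,\cdot)+\vf*u_{k+n}+O(r+D_0)\,\vf*|u_{k+n}|
+O(k^{-2})\int_0^\infty e^{-\zeta}|u_k(\cdot-\zeta)|d\zeta .
\]
Along the chain $\sum(r+D_0)\le C(rJ+L^{-3})=o(1)$ and $\sum k^{-2}=O(k_0^{-2})$. By
descending induction,
\[
u_k=\sum_{k'\ge k}\big(\ts_{k'}+O(k_0^{-2})\bar\ts_{k'}\big).
\]
This proves \eqref{Qend}. It also shows that the part of $\cK Q_\iota$ beyond
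$1.05B$ is negligible.

At times $t\ge t_1$ we have $\psi=0$. If moreover $t\le t_2$, then
$k/n\ge J\fl^{-\delta}\gg\fl$. Hence $\Theta\,0.6^j\le0.7^j$, and \eqref{room} gives
$\|\one_{t\ge t_1}Q_\iota\|_2\le C$. Times $t\le t_1$ involve only the modes
$nJ\le k\le1.2nJ$. By the first inequality in \eqref{short} with $y=1$, each step
between these modes, together with the diagonal resolvent, has norm at most $2.1$
in $\|\cdot\|_2$. So $\|\one_{t\le t_1}Q_\iota\|_2\le C\,2.1^{0.2J}\,0.81^J\le C$.
\end{proof}

\subsection{The long chain}
This subsection concerns regime II. Let
$\pi(k)=e^{-|k-\ell_0|/p}\one_{[\ell_0/2,2\ell_0]}(k)$. For $k\in k_0\N$ with
$k\ge A/(2T)$, define
\begin{equation}\label{Pdef}
P(k)=\pi(k)e^{-\nu A^3/(3k)}+\sum_{\ell>k}\sa(k,\ell;A)P(\ell),\qquad
P^+=\max(P,1).
\end{equation}
Thus $P(k)=\sum_\gamma w_\gamma$ is a sum of positive weights over decreasing paths
ending at $k$. If $\gamma$ starts at $\ell$, put
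$|\gamma|=\nu A^3/(3\ell)+\sum_{\rm steps}(1+D_0)$. Let
\[
P_*=\max\{P(k):|A/k-t_1|\le t_1/J\},\qquad\mathcal W=\{k:|A/k-t_1|\le0.1t_1\}.
\]

\begin{prop}[The frozen long chain]\label{long}
Write $t=A/k$.
\begin{enumerate}
\item $P_*\ge e^{2.9K}$, and $P(k)\ge1$ if $t_1/2\le t\le2t_1$.
\item $P^+(k)e^{\psi(t)+B(\lambda(t)-\lambda(t_1))_+}\le\fl^CP_*$. If
$|t-t_1|\ge0.09t_1$, then $P^+(k)e^{\psi(t)+2B\lambda(t)}\le e^{-K^{1/10}}P_*$.
\item For each fixed $C$, $\sum_\gamma w_\gamma e^{C\vartheta|\gamma|}\le(1+o(1))P^+(k)$.
\item If $k\in\mathcal W$ and $|k'-k|\le2nJ$, then $P(k')=(1+o(1))P(k)$.
\end{enumerate}
\end{prop}
\begin{proof}
\underline{Step 1: A good path.} From a mode $pj$ with $K<j\le2\ell_0/p$, take a
step of length $pm$, where $m=\lceil\alpha^{-1/2}(j/K)^{3/2}\rceil$. Then $m=o(j)$
and $D_0=\alpha K^3m^2/(j^2(j-m))\le C$. Since $p^\sigma\le\fl$, the weight of the
step is at least $e^{-C\fl m^\sigma}$. Repeat this until $j\le K$. The total loss
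in the exponent is at most
\[
C\fl\int_K^\infty\big(\alpha^{-1/2}(j/K)^{3/2}\big)^{\sigma-1}dj
\le C\fl\alpha^{1/3}K=o(K).
\]
The integral converges because $\sigma<\frac13$. From then on take steps of length
$p$. Put
\[
\Psi(t)=\int_t^{t_1}\frac A{pu^2}\log G_p(u)\,du .
\]
By comparison with a Riemann sum, the product of these steps between two times
$t<t'$ in $[t_*,2t_1]$ is $\exp(\Psi(t)-\Psi(t')+O(\log\fl))$. We have
$\Psi(t_*)=(3-o(1))K$, and $\Psi=o(K)$ on $[t_1/2,2t_1]$. Every class modulo $p$
contains a starting point within $p$ of $\ell_0$, and
$\nu A^3/(3\ell_0)=K/\fl$. This proves (1). Following the good path from any
given $k$ also shows that
\[
P(k)\le e^{-(3-o(1))K}P_*\quad(t\le t_*),\qquad
P(k)\le\fl^Ce^{-\Psi(t)}P_*\quad(t_*\le t\le t_1).
\]

\underline{Step 2: Proof of (2).} By \eqref{psi} and \eqref{II},
$\psi+2B\lambda\le2.6K$. This settles the cases $t\le t_*$ and $P(k)\le1$. The
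function $\log G_p$ is concave in $t^3$, so it is at least $c(1-t/t_1)$ on
$[1.1t_*,t_1]$. It is at least $-C\alpha$ on $[t_*,1.1t_*]$. Hence, for
$t_*\le t\le t_1$,
\[
\Psi(t)-\psi(t)\ge c\frac A{pt}\Big(1-\frac t{t_1}\Big)^2,\qquad
B(\lambda(t)-\lambda(t_1))\le C\frac B{nt}\Big(1-\frac t{t_1}\Big).
\]
We have $B/n\le\fl^CK^{-1}A/p$, $B\lambda(t_1)\le CJ$ and
$K\fl^{-2}\le A/(pt)\le K$. So (2) holds in this range.

For $t\ge t_1(1+1/J)$, the step of length $p$ has weight at most $1-c/J$, and the
other steps have total weight at most $\fl^CK^{-2}$. Hence $P\le\fl^CP_*$
everywhere. For $t\ge1.01t_1$ the total weight is $o(1)$, and the steps longer
than $p\sqrt K$ have weight at most $e^{-K^{\sigma/2}}$. Thus
\[
P(k)\le\tfrac12\max_{k<\ell\le k+p\sqrt K}P(\ell)+e^{-K^{1/8}}P_* .
\]
If $t\ge1.09t_1$, this inequality can be iterated $K^{1/3}$ times. This finishes
the proof of (2).

\underline{Step 3: Proof of (3).} Multiply the weight of each step by
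$e^{(1+D_0)/2}$. The step of length $n$ from $\ell$ then has weight at most
$\frac13$. The longer steps have total weight at most
$\frac13\max(1,6(pK/\ell)^3)$. The starting points of the long steps of a path are
at least $p$ apart, so the product of these maxima is at most $e^{CK}$. Hence
$\sum w_\gamma e^{|\gamma|/2}\le e^{CK}$. By H\"older's inequality,
\[
\sum w_\gamma e^{y|\gamma|}\le P^{1-2y}e^{2CKy},\qquad0\le y\le\tfrac12 .
\]
Since $K\vartheta\to0$, this proves (3).

\underline{Step 4: Proof of (4).} Translate each path by $k'-k$. As
$|k'-k|/k\le3\vartheta$ and $|k'-k|=o(p)$, its weight changes by a factor
$e^{O(\vartheta)|\gamma|+o(1)}$. The only exceptions are the paths which start within
$2nJ$ of $\ell_0/2$ or $2\ell_0$. Their total weight is at most
$e^{CK-\ell_0/(3p)}=o(1)$. Now apply (1) and (3), and exchange $k$ and $k'$.
\end{proof}

We return to the exact linear equation. Let $\tf$ be supported in
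$|\xi-A|\le0.6B$, with envelope $\bar\tf$. The \emph{seed with profile $\tf$ in the
class $\iota$} is $\wh h(k,\xi)=\pi(k)\one_{k\equiv\iota}\tf(\xi)$. Its \emph{wave}
$R_\tf$ solves $R_\tf=\cH_0h+\cK R_\tf$ for $\xi\le A+B$ and vanishes for larger
$\xi$.

\begin{cor}\label{wave}
For $k\equiv\iota$ we have $|R_\tf(k,\cdot)|\le CP^+(k)\bar\tf$. If also
$t_1/2\le A/k\le2t_1$, then $R_\tf(k,\cdot)=P(k)(\tf+o(1)\bar\tf)$.
\end{cor}
\begin{proof}
Expand $R_\tf$ over paths, with the diagonal resolvent at each mode. All
frequencies lie in $[A-B,A+B]$, we have $r\le\vartheta$, and $\sum k^{-2}=o(1)$
along each path. By \eqref{freeze}, a path contributes
$w_\gamma[\tf+O(e^{C\vartheta|\gamma|+o(1)}-1)\bar\tf]$. Now sum, using
Proposition~\ref{long}(1) and (3).
\end{proof}

\section{The quadratic interaction and the approximate solution}\label{s4}
The parameter $z\in[0,1]$ below measures the defect of $2\pi/n$-periodicity.

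\begin{prop}[Approximate solution]\label{approx}
In each regime there are $Q_0$ and $Q_{k_0}$ as in Proposition~\ref{shortchain},
and functions $h(z)$ and $R^{(1)}(z)$, affine in $z$, with the following
properties. In regime I, $R^{(1)}=0$ and we put $S=0$. In regime II we put
$S=\cN_2(R^{(1)},R^{(1)})+\cH_1(h;R^{(1)})$. Define
\[
R^\#=R^{(1)}-k_0^2Q_0+zQ_{k_0},\qquad\mathcal E=\cH_0h+\cK R^\#+S-R^\# .
\]
\begin{enumerate}
\item $h(z)$ satisfies Proposition~\ref{P}(1). The functions $h(0)$ and
$R^{(1)}(0)$ have modes in $n\Z$, and $R^{(1)}(z)$ has modes in $|k|\ge n$.
\item The coefficients of the polynomials $R^{(1)}(z)$ and $\mathcal E(z)$ are
$O(0.9^J)$ in $\|\cdot\|_1$ and $\|\cdot\|_3^*$ respectively. Those of $h(z)$ are
$O(0.9^J)$ in $|\cdot|_2$ in regime I, and in $|\cdot|_1$ in regime II.
\end{enumerate}
\end{prop}

\begin{proof}[Proof in regime I]
Let $\wh h_\iota(k,\xi)=\one_{k=\iota+nJ}\,\chi(\xi/B)/(B^2V(k,\xi))$ and
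$h=-k_0^2h_0+zh_{k_0}$. On the support of $\wh h_\iota$ we have $V\ge50^J$ and
$\xi(\lambda(t_0)-\lambda(\xi/k))\le0.04J\log57+C$. So \eqref{room} gives
$|h_\iota|_2\le C\,0.75^J$. Since $\nu B^3\to0$, we have
$\cH_0h_\iota=(1+o(1))\wh h_\iota$. Proposition~\ref{shortchain} applies to this
source, and $\mathcal E$ is negligible.
\end{proof}

\begin{proof}[Proof in regime II]
We use one narrow wave, the \emph{pump}, and two broad waves, the \emph{signals}.

\underline{Step 1: The seeds.} For $\xi\in[B,1.05B]$ define
\[
\Lambda_\iota(\xi)=\sum_{\ell\in\mathcal W,\ \ell\equiv\iota}\ \
\sum_{0<k\le1.2nJ,\ k\equiv\iota}
\frac{3kP(\ell)^2}{\ell^3}\Big(\xi-\frac{kA}\ell\Big)_+V(k,\xi).
\]
Put $y=\frac JB(\xi-kA/\ell)$. The function $e_{k\ell}=\frac BJe^{\min(y,10y)}$ is an
envelope of $(\xi-kA/\ell)_+$. When $k$ increases by $n$, the number $y$ decreases
by an amount in $[0.9,1.1]$, and $V$ is multiplied by at least $50$. Where $y\le0$,
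it is multiplied by at most $140$. Let $k_\ell$ be the largest $k\equiv\iota$ with
$y\ge0$. Summing geometric series gives
\begin{equation}\label{geom}
\sum_kk\,e_{k\ell}V(k,\xi)\sim\sum_kk\Big(\xi-\frac{kA}\ell\Big)_+V(k,\xi)
\sim nB\,V(k_\ell,\xi).
\end{equation}
In particular $|\Lambda_\iota'|\le C(J/B)\Lambda_\iota$. Keep in $\Lambda_\iota$ one
$\ell$ within $n$ of a mode which attains $P_*$. Then $\xi/k_\ell=t_1(1+O(1/J))$,
so Proposition~\ref{long}(4) and \eqref{room} give
\begin{equation}\label{Lam}
\Lambda_\iota(\xi)\ge K^{-4}BP_*^2\,0.6^{-J}e^{\xi\lambda(t_1)} .
\end{equation}

The pump is in the class $0$ and the signals are in the classes $\iota=0,k_0$.
Their profiles are
\[
\tf_\circ\big(A-\tfrac B2+\xi\big)
=\frac{0.8^Je^{-B\lambda(t_1)/2}}{B^2P_*}\,\vf\Big(\frac{K\xi}B\Big),\qquad
\tf_\iota\big(A-\tfrac B2+\xi\big)
=\frac1{B^2\int\tf_\circ}\Big(\vf*\frac{\chi(\cdot/B)}{\Lambda_\iota}\Big)(\xi).
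\]
As envelopes we take $\max\tf_\circ$ for $\xi\in[0,B/K]$, and
$C/(B^2\Lambda_\iota\int\tf_\circ)$ for $\xi\in[1.01B,1.04B]$. Both are continued
with exponential decay at rate $r$. By \eqref{Lam}, all three envelopes satisfy
\begin{equation}\label{env}
B^2P_*\,\bar\tf\,e^{\lambda(t_1)\sd_1}\le CK^5\,0.8^J .
\end{equation}
Let $H_\iota(\xi)=\int\tf_\circ(\xi')\tf_\iota(\xi'+\xi)d\xi'$, and define $\bar H_\iota$
in the same way from the envelopes. Then $H_\iota$ is supported in $I$ and has
envelope $\bar H_\iota$. Since $J/K\to0$,
\begin{equation}\label{H}
B^2\Lambda_\iota H_\iota=\chi(\xi/B)+o(1),\qquad
B^2\Lambda_\iota\bar H_\iota\le Ce^{-cr\dist(\xi,I)}\qquad\text{on }[B,1.05B].
\end{equation}

Denote the seeds by $h_\circ,h_\iota$ and their waves by $R_\circ,R_\iota$. Set
\[
h=h_\circ-k_0^2h_0+zh_{k_0},\qquad R^{(1)}=R_\circ-k_0^2R_0+zR_{k_0}.
\]
Since $J\gg\fl$, we have $K^C0.8^J\le0.9^J$. Thus \eqref{env} and $P_*\ge e^{2.9K}$
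give (1) and the bound on $|h|_1$. Replacing the time $\xi/k$ by $A/k$ changes
$\psi$ and $B\lambda$ by $O(K\vartheta)=o(1)$, and there are at most $K^3$ modes. So
Corollary~\ref{wave}, Proposition~\ref{long}(2) and \eqref{env} show that each of
the three waves satisfies
\begin{equation}\label{R1}
\|R\|_1\le0.9^J,\qquad
\big\|e^{B\lambda/2}\one_{|t-t_1|\ge0.095t_1}R\big\|_1\le e^{-K^{1/10}} .
\end{equation}
The errors in their linear equations, due to the cutoff at $A+B$, are negligible
in $\|\cdot\|_3^*$.

\underline{Step 2: The main part of $S$.} Let $g_\circ$ be the first-order profile of
the pump, that is, the free evolution of $h_\circ$ plus one kick of $R_\circ$ on the
background. Define $g_\iota$ likewise. The term $S$ is the effect of one further
kick on these profiles. We single out the interactions of a signal at
$(\ell,\xi'')$ with the pump at $(-\ell',-\xi')$, where
\[
k=\ell-\ell'>0,\quad\xi=\xi''-\xi'\in[B,1.05B],\quad\ell\in\mathcal W,\quad
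k\equiv\ell\equiv\iota,\quad|\xi'-A+\tfrac B2|\le\tfrac B{10}.
\]
Either wave may supply the last kick. Call the sum of these terms $S_\iota$. By
Proposition~\ref{multi}, $S_\iota$ and the coefficients of $S$ are $O(0.81^J)$ in
$\|\cdot\|_2^*$.

We claim that the coefficients of $S+k_0^2S_0-zS_{k_0}$ are $O(0.81^J)$ in
$\|\cdot\|_3^*$. Only $\frac B3\le|\xi|\le\frac{3B}2$ needs attention. A line is
negligible if it starts from $\bar F$ with $|\zeta|\ge B/1000$, or if one of its
kicks lies at distance more than $B/1000$ from the support of the corresponding
profile. Every other line ending in this range is an interaction of the pump with
a signal, and it satisfies all the conditions above except possibly
$\ell\in\mathcal W$. We have $k/\ell\le C\vartheta$, because the line ends after its
last kick. So if $\ell\notin\mathcal W$, the last kick occurs at distance at least
$0.095t_1$ from $t_1$. Now use the second bound in \eqref{R1}, Remark~\ref{causal}
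and $\Omega_3\le\Omega_2+B\lambda/2$. This proves the claim.

\underline{Step 3: Computation of $S_\iota$.} Put $\tau=\xi''/\ell$,
$\tau'=\xi'/\ell'$ and $\Delta=\tau-\tau'$. Then
\[
\xi-k\tau=\ell'\Delta,\qquad\xi-k\tau'=\ell\Delta .
\]
Hence each of the two kicks precedes $t=\xi/k$ exactly when $\Delta>0$. In that
case $\ell\Delta\le1.05B$ and $k\le1.2nJ$. By \eqref{geq},
\begin{equation}\label{beat}
S_\iota(k,\xi)=\sum_\ell\int\Delta_+\Big[
\mathsf e(\tau')\frac\ell{\ell'^2}R_\circ(\ell',\xi')g_\iota(\tau',\ell,\xi'')
-\mathsf e(\tau)\frac{\ell'}{\ell^2}R_\iota(\ell,\xi'')g_\circ(\tau,\ell',\xi')\Big]d\xi',
\end{equation}
where $\mathsf e(u)=\omega(u)^2\exp(-\nu\int_u^t\omega^3(\xi-ku')^2du')$. The two
terms nearly cancel, so we must compare them with relative accuracy $o(1/\ell)$.

Since $\nu B^3=o(1)$ and $\Delta\le CB/\ell$, we have $\mathsf e(\tau)=1+o(1)$ and
$\mathsf e(\tau')=\mathsf e(\tau)(1+o(1/\ell))$. Next,
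$g_\iota(\tau,\ell,\xi'')=R_\iota(\ell,\xi'')$. For $u\in[\tau',\tau]$ we have
$|\xi''-\ell u|\le1.05B$, so the damping of $g_\iota(\cdot,\ell,\xi'')$ on this
interval is $o(1/\ell)$. A background mode $m$ has $|\eta|\ge|m|u$, and $pt_1\gg B$.
Hence only the modes $m=0,\pm n$ can feed $g_\iota(\cdot,\ell,\xi'')$ on
$[\tau',\tau]$. By Corollary~\ref{wave} and Proposition~\ref{long}(4), they
contribute at most $C\ell^{-2}(1+nb_nt_1)P(\ell)\bar\tf_\iota(\xi'')$, and
$nb_nt_1=100n^2J^2=o(\ell)$. The same argument applies to the pump. Therefore
\[
g_\iota(\tau',\ell,\xi'')=R_\iota(\ell,\xi'')+o(1/\ell)P(\ell)\bar\tf_\iota(\xi''),\qquad
g_\circ(\tau,\ell',\xi')=R_\circ(\ell',\xi')+o(1/\ell)P(\ell)\bar\tf_\circ(\xi').
\]
Finally,
\[
\frac\ell{\ell'^2}-\frac{\ell'}{\ell^2}=(1+o(1))\frac{3k}{\ell^2},\qquad
(\ell\Delta)_+=\Big(\xi-\frac{kA}\ell+O(\vartheta B)\Big)_+
=\Big(\xi-\frac{kA}\ell\Big)_++o(1)e_{k\ell}.
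\]
Inserting these relations and Corollary~\ref{wave} in \eqref{beat} gives
\[
S_\iota(k,\xi)=\sum_{\ell\in\mathcal W,\ \ell\equiv\iota}\frac{3kP(\ell)^2}{\ell^3}
\Big[\Big(\xi-\frac{kA}\ell\Big)_+H_\iota(\xi)+o(1)\,e_{k\ell}(\xi)\bar H_\iota(\xi)\Big].
\]
By \eqref{geom} and \eqref{H}, $S_\iota$ satisfies the hypotheses of
Proposition~\ref{shortchain}. Let $Q_\iota$ be its response. Then $\mathcal E$ equals
$S+k_0^2S_0-zS_{k_0}$ up to negligible terms, and Step 2 completes the proof.
\end{proof}

\section{Bounds for the error terms and the secondary instability}\label{s5}
We now prove Proposition~\ref{P}. For $R=R^\#+\widetilde R$, equation \eqref{fix}
becomes
\begin{equation}\label{rem}
\widetilde R=\cG\big[\mathcal E+\cN(h,R^\#+\widetilde R)-S\big].
\end{equation}
Give degree $1$ to $R^{(1)}$ and degree $2$ to $Q_\iota$ and $\widetilde R$. Give $h$
degree $2$ in regime I and degree $1$ in regime II. When $\cN$ is expanded, $S$ is
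exactly the sum of the terms of total degree $2$. Proposition~\ref{multi} applies
with $a=3$ to all the other terms.

\subsection{The symmetric solution}
Let $z=0$ and work with modes in $n\Z$, so that we may take all $\kappa_i=n$. By
Propositions~\ref{lin}, \ref{multi} and \ref{approx}, the right side of \eqref{rem}
has size and Lipschitz constant $O(\Gamma n^{-2})$ on the unit ball of
$\|\cdot\|_3$. So there is a solution $\widetilde R^{\rm sym}$ with
$\|\widetilde R^{\rm sym}\|_3\le C\Gamma n^{-2}$.

\subsection{Breaking the symmetry}
Write
\[
\widetilde R=\widetilde R^{\rm sym}+U',\qquad U=zQ_{k_0}+U',\qquad
0\le z\le n^{-2},\qquad\|U'\|_3\le20n^{-2}.
\]
We call $k$ \emph{slow} if $|k|\le\sqrt n$. Let $\varpi_k(\xi)$ be the weight
$\Theta e^{\Omega_2}/\mu$ at $(k,\xi)$.

\begin{prop}[Reduction to a renewal equation]\label{reduce}
On this set, equation \eqref{rem} has the form
\begin{equation}\label{Ueq}
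U'=\cG\cT U+\mathcal F(z,U').
\end{equation}
Here $\mathcal F(0,0)=0$, and $\mathcal F$ has Lipschitz constant $o(1)$ with respect
to $|z|+\|U'\|_3$, also in the modified norms of Remark~\ref{causal}. The operator
$\cT$ acts on each slow mode separately and vanishes on the other modes. For slow
$k>0$,
\begin{equation}\label{Top}
\cT U(k,\xi)=\frac{k_0^2}{k^2}\int_1^{1.1}\big(\mathsf c\,\chi_1(x)+O(k_0^{-2})\big)
(\one_{t>4B/n}U)(k,\xi-Bx)\,dx,
\end{equation}
where $\mathsf c=\mathsf c(k,\xi,x)\in[0.9,1]$. On the mode $k$, the norm of $\cG\cT$
from $\|\cdot\|_2$ to $\|\cdot\|_3$ is at most $2.5k_0^2/k^2$.
\end{prop}
\begin{proof}
Subtract the equation for $\widetilde R^{\rm sym}$ from \eqref{rem}. The resulting
series converge geometrically, since $\theta(n)=o(1)$ and $\theta(1)\|U\|_2=o(1)$.
Proposition~\ref{multi} gives the following Lipschitz constants.
\begin{itemize}
\item The term $\mathcal E$ and the terms containing $h$ or $R^{(1)}$ give
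$O(n^{3/2}0.9^J)$.
\item The terms with at least two factors $U$, with at least three kicks, or with
a factor $\widetilde R^{\rm sym}$ give $O(\Gamma^2n^{-2})$.
\end{itemize}
Only $-2k_0^2\cN_2(Q_0,U)$ remains. In this term the modes of $U$ which are not
slow give $O(\Gamma/n)$. Slow modes at times $t\le4B/n$ have $|\xi|\le B/2$ and
$B\lambda/2\ge\frac13\log J$. Their norm $\|\cdot\|_1$ is thus at most
$J^{-1/3}\|U\|_2$, and they give $O(\Gamma J^{-1/3})$. All these constants are
$o(1)$ by \eqref{both}.

Consider now a slow kick $(\ell_2,\xi_2)$ at a time $\tau_2>4B/n$. It comes after
the kick $(\ell_1,\xi_1)$ of $Q_0$. Lines with $|\zeta|\ge B$ are negligible, so
assume $|\zeta|<B$. Put $k'=m+\ell_1\in n\Z$. If $k'\ne0$, then
$\eta(\tau_2)=\zeta+\xi_1-k'\tau_2$ has the sign of $-k'$, whereas $k=k'+\ell_2$ has
the sign of $k'$. This contradicts $\eta(\tau_2)=k(t-\tau_2)$. Hence $k'=0$: the
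line passes through the spatial average.

For $k>0$ this forces $\ell_1=-m=n$, $\ell_2=k$ and
$\eta(\tau_1)=\eta(\tau_2)=\xi_1+\zeta=:Bx$. By \eqref{series}, the kernel with respect
to $dx$ is
\[
\frac{k_0^2}{k^2}\,\frac{b_nB^3x^2}{n^2}\int\vf(\zeta)Q_0(n,Bx-\zeta)\,
\omega(\tau_1)^2\omega(\tau_2)^2e^{-D}d\zeta .
\]
Along the line $|\eta|\le1.1B$, so $D\le0.07$ by \eqref{both}. Now \eqref{Qend} gives
\eqref{Top}.

Let $k$ be slow and $t>4B/n$. Then $\Theta=1$, $\psi=0$ and $\sd(\xi)=\xi$. For
$\xi\le B$, the function $\Omega_2(\xi/k,\xi)$ decreases. For $\xi\ge B$ we have
$B(\lambda_1+t|\lambda_1'|)\le C\Gamma/\sqrt n=o(1)$, and both $B\lambda_2$ and
$B|\lambda_2+t\lambda_2'|$ are at most $0.01$. Together with \eqref{mu}, this gives
\begin{equation}\label{varpi}
|(\log\varpi_k)'|\le0.06/B,\qquad\Omega_3-\Omega_2\le0.01\qquad(\xi\ge B).
\end{equation}
So $\cT$ has norm at most $2.4k_0^2/k^2$. On slow modes $\cK$ is diagonal, and
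therefore $\cG=1+O(k_0^{-2})$ there.
\end{proof}

\subsection{Choice of $z$ and the lower bound}
In the term $\cT U$ of \eqref{Ueq}, truncate the modes $\pm k_0$ of $U$ pointwise at
the level $B^2\varpi_{k_0}|U|=n^{-2}$. The function $Q_{k_0}$ has no other slow
modes. The right side of the truncated equation therefore has norm at most
\[
5n^{-2}+0.65\|U'\|_3+o(n^{-2})\le20n^{-2}.
\]
Insert the factor $e^{-10k_0t/B}$ in the norm. The delay in \eqref{Top} then
reduces the norm of $\cT$ on the modes $\pm k_0$ by a factor $e^{-10}$, and the
truncated map becomes a contraction. Its fixed point $U'(z)$ is continuous in $z$,
and $U'(0)=0$.

Put $\mathsf M(z)=B^2\sup_\xi\varpi_{k_0}|U(k_0,\xi)|$. Then $\mathsf M(0)=0$. Since
$\max\chi\ge60$, formula \eqref{Qend} gives $\mathsf M(n^{-2})\ge(59-20)n^{-2}$. We
fix $z>0$ with $\mathsf M(z)=n^{-2}$. For this $z$ the truncation is inactive, so
$R=R^\#+\widetilde R$ solves \eqref{fix}. Moreover $R(k_0,\cdot)=U(k_0,\cdot)$.

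It remains to show that the supremum is essentially attained at time $T$. Put
\[
X(x)=z^{-1}B^2\varpi_{k_0}(Bx)U(k_0,Bx),\qquad M(x)=1+\sup_{x'\le x}|X(x')|,\qquad
x_*=k_0T/B .
\]
Restrict \eqref{Ueq} to times at most $Bx/k_0$. This gives $\|U'\|_3\le CzM(x)$ on
that interval, so $\mathcal F$ contributes $o(1)M(x)$ to $X(x)$. For $x\le1$ both
$Q_{k_0}$ and $\cG\cT U$ vanish at $(k_0,Bx)$, and so $X=o(1)$ there. For $x\ge1$,
formulas \eqref{Qend}, \eqref{Top} and \eqref{varpi} give
\[
X(x)=X_0(x)+\int\tilde{\mathsf c}(x,x')\chi_1(x')(\one_{[1,\infty)}X)(x-x')\,dx'
+O(k_0^{-2})M(x),
\]
with $\chi\le X_0\le2\chi$ and $0.8\le\tilde{\mathsf c}\le1.1$. We take $k_0$ so large
that Lemma~\ref{renewal} applies. Since $x_*\ge L/4\to\infty$, it gives
$X(x_*)\ge cM(x_*)\ge cn^{-2}/z$. Finally $\lambda(T)=0$ and $\mathfrak m(k_0T)\le1$,
so $\varpi_{k_0}(k_0T)\le2$. Hence $R(k_0,k_0T)\ge c(nB)^{-2}$, which proves
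Proposition~\ref{P}.\qed

\section{Proof of the instability results}\label{s6}
\begin{proof}[Proof of Theorems~\ref{T1} and \ref{T2}]
Take $F(0)=\bar F+h$, with $h$ from Proposition~\ref{P}.

\underline{Positivity and size of the data.} On the support of $\wh h$, the Fourier
weight of $\cX$ is $e^{o(J)}$ in regime I. In regime II it is at most $e^K$, because
$(K\nu^{-1/3})^s=o(K)$ and $K\ge(N+10)\log\frac1\nu$. In both regimes, therefore,
\[
\|h\|_{\cX}+\sup\la v\ra^{2m_0}|h|\le\nu^5 .
\]
Since $\bar F\ge\frac\epsilon2\mathscr P$ and $\epsilon\ge\nu^{1/3}$, we have $F(0)>0$.
Also $\iint f(0)=0$, and
\[
\|f(0)\|_{\cX}\le C\sum_mb_m\,m^Ne^{\lambda_0m^s}+\nu^5 .
\]
In regime I we have $b_n\le Cn^8B^{3s-1}$ and $n\sim(\log\frac1\nu)^3$. This gives the
size in Theorem~\ref{T2}. In regime II the right side is at most
\[
\nu^{1/3}K^2\fl^Ce^{C\fl^{s/\sigma}},\qquad\text{where}\qquad
\nu^{1/3}K^2=(N+10)^2\nu^{\frac{1-3s}{3-3s}}\big(\log\tfrac1\nu\big)^2 .
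\]
We have $\fl\sim\log\log\frac1\nu$ if $s=0$, and $\fl\sim\log\frac1\nu$ if $s>0$. This
gives the sizes in Theorem~\ref{T1}. The times $\check T$ in that theorem are
admissible in \eqref{both}, because $1/(\nu B^2)=\nu^{-1/3}\fl^{1+2\delta}$.

\underline{Lower bounds.} By Proposition~\ref{P},
$\varrho:=\wh\rho(\check T,k_0)\ge c(nB)^{-2}$. Hence
$\|E(\check T)\|_{L^2}\ge c(nB)^{-2}$. This is the required bound in regime I. In
regime II it suffices as well, since $(nB)^{-2}\sim\nu^{2/3}\fl^{-2\delta}$. The energy
identity
\[
\frac d{d\tilde t}\Big(\iint v^2F+\int E^2\Big)=2\nu\iint(1-v^2)F
\]
shows that $\iint|v|F\le C$ up to time $\nu^{-1}$. So $\wh f(\check T,k_0,\cdot)$ is
$C$-Lipschitz, and it is at least $\varrho/2$ on $[-c\varrho,c\varrho]$. Therefore
\[
\|\la\pa_x,\pa_v\pm\check T\pa_x\ra^jP_{\neq}f(\check T)\|_{L^2}\ge
c\,\check T^j\varrho^{3/2}\ge\nu^{1-\frac j3+o(1)} .
\]
The choices $j=0$ and $j=7$ give the last two inequalities in \eqref{concl}.
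\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
For $s>0$ use Theorem~\ref{T1}(2). For $s=0$ use Theorem~\ref{T2} with
$B=\nu^{-1/3}/\log\frac1\nu$, for which the data have size at most
$\nu^{1/3}(\log\frac1\nu)^C$. In both cases take the largest admissible $\check T$.
Then $\nu^{1/3}\check T/\log\frac1\nu\to\infty$, so $e^{-c\nu^{1/3}\check T}$ is smaller
than every power of $\nu$. On the other hand,
$\|P_{\neq}f(\check T)\|_{L^2}\ge\nu^{1.1}$.
\end{proof}

\appendix
\section{A perturbed renewal equation}
\begin{lem}\label{renewal}
There are $\delta_0,c_0,x_0>0$, depending only on $\chi$, with the following property.
Let
\[
\mathcal LY(x)=\int\tilde{\mathsf c}(x,x')\chi_1(x')Y(x-x')\,dx',\qquad
0.8\le\tilde{\mathsf c}\le1.1,\qquad\chi\le X_0\le2\chi .
\]
Let $X$ be real and bounded on $(-\infty,x_*]$ and vanish for $x<1$. Put
$M(x)=1+\sup_{x'\le x}|X(x')|$. If $|X-X_0-\mathcal LX|\le\delta_0M$, then
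$X\ge c_0M$ on $[x_0,x_*]$.
\end{lem}
\begin{proof}
The kernel of $\mathcal L$ has mass in $[1.6,2.2]$ and delays in $[1,2]$. Put
$m_Y(x)=\inf_{[x-2,x]}Y$. Suppose that $Y\ge0$ on $[a-2,a]$ and that $Y=\mathcal LY$
beyond $a$. Then $m_Y$ is nondecreasing on $[a,\infty)$, and
$m_Y(x+3)\ge1.6\,m_Y(x)$.

Choose $j$ such that $\chi_1^{*j}$ has a positive lower bound on some interval
$[b,b+4]$. Let $x\ge a+H_0$, where $H_0=2j+b+4$, and put
$\mathcal I=[x-b-4,x-b-2]$. Iterating the equation $j$ times gives
$m_Y(x)\ge c\int_{\mathcal I}Y$. Gronwall's inequality gives
$Y(x)\le C\int_{\mathcal I}Y$. So there is $C_1\ge1$ with
\begin{equation}\label{harnack}
Y(x)\le C_1m_Y(x),\qquad x\ge a+H_0 .
\end{equation}
Next, let $Y$ agree with $X$ up to $a$ and solve $Y=X_0+\mathcal LY$ afterwards. For
each fixed $H$, induction over unit intervals gives
\begin{equation}\label{pert}
|X-Y|\le C_H\delta_0M(a),\qquad M\le C_HM(a)\qquad\text{on }[a,a+H].
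\end{equation}

Start with $a=\frac12$. Then $Y\ge\mathcal L^jX_0$, which has a positive lower bound
on a fixed interval $[a_1-2,a_1]$ with $a_1>2$. For small $\delta_0$, \eqref{pert}
gives $m_X(a_1)\ge c_1M(a_1)$. We may assume $c_1\le1/(4C_1)$.

Suppose now that $m_X(a)\ge c_1M(a)$ for some $a\ge a_1$. On $[a,a+H_0]$ we have
$Y\le2.2^{H_0+1}M(a)$. Fix $H\ge H_0$, depending only on $c_1$ and $H_0$, so large that
$m_Y(a+H)\ge2.2^{H_0+1}M(a)$. By \eqref{harnack}, $Y\le C_1m_Y(a+H)$ on $[a,a+H]$. For
small $\delta_0$, \eqref{pert} then gives
\[
M(a+H)\le3C_1m_Y(a+H),\qquad m_X(a+H)\ge\tfrac34m_Y(a+H).
\]
So the hypothesis passes from $a$ to $a+H$, provided $a+H\le x_*$. On
$[a,\min(a+H,x_*)]$ we also have $X\ge\frac12c_1M(a)\ge c_0M$. The lemma follows
with $x_0=a_1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bj} J. Bedrossian, \emph{Suppression of plasma echoes and Landau damping in
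Sobolev spaces by weak collisions in a Vlasov-Fokker-Planck equation}, Ann. PDE 3
(2017), arXiv:1704.00425.
\bibitem{Be} J. Bedrossian, \emph{Nonlinear echoes and Landau damping with
insufficient regularity}, Tunis. J. Math. 3 (2021), arXiv:1605.06841.
\bibitem{BMM} J. Bedrossian, N. Masmoudi, C. Mouhot, \emph{Landau damping:
paraproducts and Gevrey regularity}, Ann. PDE 2 (2016).
\bibitem{BZZ} J. Bedrossian, W. Zhao, R. Zi, \emph{Landau damping, collisionless
limit, and stability threshold for the Vlasov-Poisson equation with nonlinear
Fokker-Planck collisions}, arXiv:2402.14082.
\bibitem{CLT} S. Chaturvedi, J. Luk, T. Nguyen, \emph{The Vlasov-Poisson-Landau system
in the weakly collisional regime}, J. Amer. Math. Soc. 36 (2023), arXiv:2104.05692.
\bibitem{De} P. Degond, \emph{Global existence of smooth solutions for the
Vlasov-Fokker-Planck equation in 1 and 2 space dimensions}, Ann. Sci. \'Ecole Norm.
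Sup. 19 (1986).
\bibitem{DM} Y. Deng, N. Masmoudi, \emph{Long-time instability of the Couette flow in
low Gevrey spaces}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl
equations}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{GNR} E. Grenier, T. Nguyen, I. Rodnianski, \emph{Plasma echoes near stable
Penrose data}, arXiv:2004.05984.
\bibitem{GS} Y. Guo, W. Strauss, \emph{Nonlinear instability of double-humped
equilibria}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 12 (1995).
\bibitem{IPWW} A. Ionescu, B. Pausader, X. Wang, K. Widmayer, \emph{Nonlinear Landau
damping and wave operators in sharp Gevrey spaces}, preprint (2024).
\bibitem{LY} Y. Luo, \emph{Weak collision effect on nonlinear Landau damping for the
Vlasov-Poisson-Fokker-Planck system}, arXiv:2401.05601.
\bibitem{Lu} Y. Luo, \emph{Eventual collisional relaxation after large echo-driven
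amplification in a weakly collisional Vlasov-Poisson-Fokker-Planck system},
arXiv:2611.16761.
\bibitem{Lu3} Y. Luo, \emph{Infinitely many plasma echo cascades and Sobolev norm
divergence at the Gevrey-3 threshold}, arXiv:2611.25540.
\bibitem{MV} C. Mouhot, C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011).
\bibitem{Pe} O. Penrose, \emph{Electrostatic instabilities of a uniform non-Maxwellian
plasma}, Phys. Fluids 3 (1960).
\bibitem{VO} H. D. Victory, B. P. O'Dwyer, \emph{On classical solutions of
Vlasov-Poisson Fokker-Planck systems}, Indiana Univ. Math. J. 39 (1990).
\bibitem{ZZlow} W. Zhao, R. Zi, \emph{Optimal stability threshold in lower regularity
spaces for the Vlasov-Poisson-Fokker-Planck equations}, arXiv:2603.29204.
\bibitem{ZZ} W. Zhao, R. Zi, \emph{Stability of plasma echo growth and the sharp Sobolev
stability threshold for the Vlasov-Poisson-Landau equation}, arXiv:2611.20080.
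\bibitem{Zi} C. Zillinger, \emph{On echo chains in Landau damping: traveling wave-like
solutions and Gevrey 3 as a linear stability threshold}, Ann. PDE 7 (2021).
\end{thebibliography}
\end{document}
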